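\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem*{modelsituation}{Model Situation}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Fp}{\mathbb{F}_p}
\DeclareMathOperator{\Fix}{Fix}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Low}{Low}

\begin{document}

\title[Acyclic orientations and conjugacy classes]{Acyclic orientations and conjugacy classes of finite-order elements}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For each $m\geq 2$ that is not a prime power, we construct a hyperbolic group with a subgroup of type VF that has infinitely many conjugacy classes of elements of order $m$. The construction uses Morse theory on a cube complex of acyclic orientations.

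When $m$ is a prime power, not even type FP$_\infty$ is possible. In that case we give examples of type F$_n$ for every finite $n$.
\end{abstract}

\maketitle

\section*{Introduction}

A hyperbolic group has finitely many conjugacy classes of finite-order elements, but its subgroups need not. Brady, Clay and Dani \cite{BCD2}, continuing \cite{BCD1}, found a finitely presented subgroup of a hyperbolic group with infinitely many conjugacy classes of involutions. Their subgroup is not of type F$_3$. Without a hyperbolic ambient group, there are examples of type F$_n$ due to Feighn--Mess \cite{FM}, and of type VF due to Leary \cite{Le}, who built on Leary--Nucinkis \cite{LN}. (A group has type VF if some finite-index subgroup has a finite classifying space.) Non-hyperbolic subgroups of hyperbolic groups are now known to exist of every type F$_n$ \cite{LIP} and of type F \cite{IMM}. Those subgroups are torsion-free, and we know of no earlier improvement on \cite{BCD2}.

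In this paper we determine how far the theorem of \cite{BCD2} can be improved. Let $m\geq 2$ and $1\leq n\leq\infty$.
\begin{quote}
\emph{Some hyperbolic group has a subgroup of type} F$_n$ \emph{with infinitely many conjugacy classes of elements of order $m$ if and only if $n<\infty$ or $m$ is not a prime power. If $m$ is not a prime power, the subgroup can be chosen of type} VF.
\end{quote}
The obstruction is Proposition~\ref{prop:obstruction}, the case $n<\infty$ is Theorem~\ref{thm:Fn}, and the examples of type VF are in Theorem~\ref{thm:VF}.

Both families of examples use a gluing construction (Section~\ref{sec:glue}) modelled on the Bestvina--Brady groups \cite{BB} as they are used in \cite{LN,Le}, with the tori replaced by spaces that have hyperbolic fundamental group. In Section~\ref{sec:ball} these spaces are the ball quotients of Llosa Isenrich--Py \cite{LIP}. In Section~\ref{sec:VF} we need nested spaces whose infinite cyclic covers have finite homotopy type, and we build them from acyclic orientations of a graph. The closest idea we know is due to Lafont, Minemyer, Sorcar, Stover and Wells \cite{LMSSW}; see also \cite{IMN}. In the game of \cite{JNW}, they orient the non-edges of a flag complex so that the vertices missing from an ascending link form a simplex. That simplex may be empty. Allowing only acyclic orientations makes it nonempty, and on a sphere this removes all critical points. We do not use the fibered hyperbolic manifolds of \cite{IMM,Guo}.

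For non-cyclic finite subgroups our answer is complete for $n<\infty$, but only partial for type VF; see Remark~\ref{rk:end}.

\section{Counting conjugacy classes}\label{sec:count}

Conjugacy classes will be distinguished by the heights of fixed sets, as in \cite{LN,BCD2}.

\begin{proposition}\label{prop:count}
Let $G$ act on a space $\widetilde X$, let $\varphi\colon G\to\Z$ be a nonzero homomorphism with kernel $K$, and let $f\colon\widetilde X\to\R$ satisfy $f(gx)=f(x)+\varphi(g)$. Suppose $Q\leq G$ is finite and $f(\Fix Q)$ is nonempty and bounded. Then the conjugates of $Q$ fall into infinitely many $K$-conjugacy classes of subgroups of $K$. If $Q$ is cyclic, the conjugates of a generator fall into infinitely many $K$-conjugacy classes of elements.
\end{proposition}

\begin{proof}
Finite subgroups lie in $K$. The supremum of $f$ on the fixed set of a subgroup is invariant under conjugation by $K$. For $gQg^{-1}$ it equals $\sup f(\Fix Q)+\varphi(g)$, which takes infinitely many values.
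\end{proof}

\begin{modelsituation}
Let a finite group $Q$ act by isometries on a compact, connected, locally CAT(0) space $X$. Let $\varphi\colon X\to S^1=\R/\Z$ be $Q$-invariant and nonzero on $\pi_1$. Suppose $\varphi$ is constant on some component $F$ of the fixed set of $Q$. Take a base point in $F$ and put
$$G=\pi_1(X)\rtimes Q,\qquad K_0=\ker\varphi_*,\qquad K=K_0\rtimes Q .$$
Then $G$ acts properly and cocompactly on $\widetilde X$, and $\varphi_*$ extends to $G$ with kernel $K$. The fixed set of $Q$ in $\widetilde X$ is convex, so it lies over $F$, and a lift $f\colon \widetilde X\to\R$ of $\varphi$ is constant on it. Hence Proposition~\ref{prop:count} applies.

We write $\widehat X$ for the pullback of the cover $\R\to S^1$ along $\varphi$. Each component of $\widehat X$ is a classifying space for the finite-index subgroup $K_0$ of $K$.
\end{modelsituation}

The next proposition limits what is possible. For virtually torsion-free groups it is due to Brown \cite[IX.13.2]{Bro1}. We give a Smith theory argument that avoids this hypothesis.

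\begin{proposition}\label{prop:obstruction}
Let $K$ be a subgroup of type \textup{FP}$_\infty$ of a hyperbolic group, and let $m$ be a power of a prime $p$. Then $K$ has finitely many conjugacy classes of elements of order $m$.
\end{proposition}

\begin{proof}
Let $R$ be the barycentric subdivision of a contractible Rips complex of the hyperbolic group. It is finite-dimensional, and $K$ acts with finite stabilizers. Exhaust $R$ by $K$-cocompact subcomplexes $R_1\subset R_2\subset\cdots$. By Brown's criterion \cite[Theorem~2.2]{Bro2}, each $R_j$ includes into some $R_{j'}$ by a map that is zero on reduced integral homology. Applying this twice gives the same statement with $\Fp$ coefficients.

Let $C$ be cyclic of order $m$. For $B\leq C$, form the bounded chain complex
$$D(B)=\varinjlim_j\ \prod_{\omega\in\mathrm{Hom}(C,K)}\widetilde C_*\big(R_j^{\omega(B)};\Fp\big),$$
where $\widetilde C_*$ denotes augmented simplicial chains. By the previous paragraph, $D(1)$ is acyclic.

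Suppose that $D(B')$ is acyclic and that $B'<B$ has index $p$. The group $P=B/B'$ acts on $D(B')$, through $\omega$ on the factor indexed by $\omega$, and it acts trivially on the subcomplex $D(B)$. The terms of the quotient complex are direct limits of products of free $\Fp P$-modules, so they have zero Tate cohomology. Therefore
$$\widehat H^*(P;\Fp)\otimes H_*(D(B))\cong\widehat H^*(P;D(B))\cong\widehat H^*(P;D(B'))=0,$$
and $D(B)$ is acyclic.

By induction $D(C)$ is acyclic, so the cycle $(1)_\omega$ in degree $-1$ is a boundary. This says that there is one $j$ such that every $\omega(C)$ fixes a vertex of $R_j$. Thus every element of order $m$ is conjugate in $K$ into one of finitely many finite vertex stabilizers.
\end{proof}

\section{Gluing along a colored complex}\label{sec:glue}

Fix a finite set $I$ of colors. A simplicial complex $\Lambda$ is \emph{colored} if its vertices are assigned colors so that adjacent vertices have different colors. We write $c(\sigma)\subset I$ for the set of colors of a simplex $\sigma$, and we allow $\sigma=\emptyset$.

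A CW complex $W$ is \emph{stratified} if it comes with subcomplexes $W_J$, for $J\subset I$, such that $W_I=W$ and $W_J\cap W_{J'}=W_{J\cap J'}$. The \emph{support} $\supp(w)$ of a point $w$ is the smallest $J$ with $w\in W_J$.

\begin{definition}
Let
$$W(\Lambda)=\{(w,\sigma): w\in W,\ \sigma \text{ a simplex of }\Lambda,\ c(\sigma)=\supp(w)\}.$$
For each $\sigma$, the pairs $(w,\tau)$ with $\tau\subset\sigma$ form a copy $W_\sigma$ of $W_{c(\sigma)}$. We give $W(\Lambda)$ the CW structure of the union of these copies. Note that $W_\sigma\cap W_{\sigma'}=W_{\sigma\cap\sigma'}$.
\end{definition}

A group that acts on $\Lambda$ preserving colors also acts on $W(\Lambda)$. If it fixes no vertex of $\Lambda$, then its fixed set in $W(\Lambda)$ is $W_\emptyset$. A map $\varphi\colon W\to S^1$ gives an invariant map $W(\Lambda)\to S^1$, and the associated cyclic cover is $\widehat W(\Lambda)$. We will apply the following lemma to $\widehat W$.

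\begin{lemma}\label{lem:glue}
Let $W$ be stratified and let $\Lambda$ be colored.
\begin{enumerate}
\item Suppose $\Lambda$ is finite and $(n-1)$-connected. If each $W_J$ with $J\neq\emptyset$ is homotopy equivalent to a complex with finite $n$-skeleton, then so is $W(\Lambda)$.
\item Suppose $\Lambda$ is contractible and $T\cong\Z$ acts on it freely and cocompactly, preserving colors. Let $T$ act on $\R$ by integer translations. If each $W_J$ with $J\neq\emptyset$ is homotopy equivalent to a finite complex, then so is $(W(\Lambda)\times\R)/T$.
\end{enumerate}
\end{lemma}

\begin{proof}
The order complex of the poset of all simplices of $\Lambda$, including $\emptyset$, is the cone $C\Lambda'$ on the barycentric subdivision $\Lambda'$. Let $E\subset W\times C\Lambda'$ be the union of the products $W_{c(\sigma_0)}\times[\sigma_0,\dots,\sigma_k]$ over all chains $\sigma_0\subsetneq\dots\subsetneq\sigma_k$. This is the homotopy colimit of the subcomplexes $W_\sigma$. The natural map $E\to W(\Lambda)$ is a homotopy equivalence, since the preimage of each open cell is the product of that cell with a cone. Let $B$ be the part of $E$ over $\Lambda'$. Then $E$ is obtained by gluing $W_\emptyset\times C\Lambda'$ to $B$ along $W_\emptyset\times\Lambda'$.

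In case (1), the pair $(C\Lambda',\Lambda')$ is $n$-connected. So, up to homotopy, $E$ is obtained from $B$ by attaching cells of dimension greater than $n$. The space $B$ is built in finitely many steps, each of which attaches some $W_J\times\Delta^k$, with $J\neq\emptyset$, along $W_J\times\partial\Delta^k$. Such steps preserve the property of having finite $n$-skeleton up to homotopy.

In case (2), the inclusion $B\subset E$ is a homotopy equivalence, and $T$ acts freely on $B$. Hence
$$(W(\Lambda)\times\R)/T\simeq(B\times\R)/T\simeq B/T .$$
The space $B/T$ is built in finitely many steps of the same kind, one for each cell of $\Lambda'/T$.
\end{proof}

\section{Examples arising from complex hyperbolic lattices}\label{sec:ball}

We use the following facts, all of which can be found in \cite[\S\S1--3]{LIP}. Here $\Sigma^k$ denotes the homotopical BNSR invariant.

\begin{itemize}
\item[(L1)] A cocompact arithmetic lattice of the simplest type in $\mathrm{PU}(D,1)$ has a torsion-free finite-index subgroup whose ball quotient is immersed by its Albanese map. This is due to Eyssidieux \cite{Ey}, and the property passes to finite covers.
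\item[(L2)] Every complex torus $\mathcal A$ has a holomorphic $1$-form $\alpha$ that vanishes on no nontrivial subtorus. If $N$ is a closed aspherical K\"ahler manifold of dimension $d\geq2$ and $\psi\colon N\to \mathcal A$ is a finite holomorphic map, then the class of $\mathrm{Re}\,\psi^*\alpha$ lies in $\Sigma^{d-1}(\pi_1N)\cap-\Sigma^{d-1}(\pi_1N)$.
\item[(L3)] The sets $\Sigma^k$ are open and decrease with $k$. A rational class in $\Sigma^k\cap-\Sigma^k$ has kernel of type F$_k$ (Renz).
\end{itemize}

\begin{theorem}\label{thm:Fn}
Let $Q$ be a nontrivial finite group and let $1\leq n<\infty$. There is a \textup{CAT}$(-1)$ group with a subgroup $K$ of type \textup{F}$_n$ that has infinitely many conjugacy classes of subgroups isomorphic to $Q$. If $Q$ is cyclic of order $m$, then $K$ has infinitely many conjugacy classes of elements of order $m$.
\end{theorem}

\begin{proof}
\emph{Step 1. The stratified manifold.}
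Let $I=\{0,\dots,n\}$ and $D=(n+1)^2$. Split $\C^D$ into coordinate subspaces $V_i$, for $i\in I$, each of dimension $n+1$. The integral unitary group of the form
$$|z_1|^2+\dots+|z_D|^2-\sqrt2\,|z_0|^2$$
over $\mathbb Q(\sqrt2,\sqrt{-1})$ gives a cocompact arithmetic lattice $\Gamma<\mathrm{PU}(D,1)$ of the simplest type. It contains commuting involutions $r_i$, where $r_i$ is $-1$ on $V_i$ and fixes the other coordinates. Choose a normal subgroup of $\Gamma$ as in (L1), and let $W$ be its ball quotient, scaled to have curvature at most $-1$.

The $r_i$ act on $W$ and fix the image $w_0$ of the origin. Let $F_i$ be the component of $\Fix(r_i)$ through $w_0$. It is a closed, totally geodesic, complex submanifold of codimension $n+1$, and every $r_j$ preserves it. Put $W_J=\bigcap_{i\notin J}F_i$, and triangulate $W$ so that these are subcomplexes. For $J\neq\emptyset$, each component of $W_J$ is a ball quotient of dimension at least $n+1$. The point $w_0$ is isolated in $W_\emptyset$.

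\medskip\noindent
\emph{Step 2. The map to the circle.}
The Albanese map of $W$ is finite on each component $N$ of each $W_J$ with $J\ne\emptyset$. By (L2), one class in $H^1(W;\R)$ restricts into $\Sigma^n\cap-\Sigma^n$ on all of these finitely many components. By (L3) we may perturb and rescale it to be integral. The resulting map $\varphi\colon W\to S^1$ is nonzero on each $\pi_1N$, with kernel of type F$_n$. So each $\widehat W_J$ with $J\neq\emptyset$ has finite $n$-skeleton up to homotopy.

\medskip\noindent
\emph{Step 3. The gluing.}
Let $\Lambda$ be the join of $n+1$ copies of the set $Q$, with the $i$th copy colored $i$. It is $(n-1)$-connected, and $Q$ acts on it diagonally, fixing no vertex.

The space $X=W(\Lambda)$ can be built in stages. Put $X_{-1}=W$, and obtain $X_i$ by gluing $|Q|$ copies of $X_{i-1}$ along the preimage of $F_i$. Then $X=X_n$. The involution $r_i$ acts isometrically on $X_{i-1}$, and the preimage of $F_i$ is a union of components of its fixed set. If $X_{i-1}$ is locally CAT$(-1)$, this preimage is therefore locally convex, and $X_i$ is locally CAT$(-1)$ by the gluing theorem \cite[II.11]{BH}. Hence $X$ is locally CAT$(-1)$.

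We are in the Model Situation with $F=\{w_0\}$. By Lemma~\ref{lem:glue}(1), $K_0$ has type F$_n$, and hence so does $K$.
\end{proof}

\section{Conjugacy classes in type VF subgroups of hyperbolic groups}\label{sec:VF}

This section contains our main construction.

\begin{theorem}\label{thm:VF}
Suppose $m\geq2$ is not a prime power. There is a hyperbolic group $G$, acting properly and cocompactly on a \textup{CAT}$(0)$ cube complex, and a homomorphism $G\to\Z$ whose kernel is of type \textup{VF} and has infinitely many conjugacy classes of elements of order $m$.
\end{theorem}

In subsections \ref{ss:W} and \ref{ss:morse} we construct a stratified cube complex $W$ for which each $\widehat W_J$, $J\neq\emptyset$, has finite homotopy type. In subsection~\ref{ss:Lambda} we construct a contractible complex $\Lambda$ on which a cyclic group of order $m$ acts without fixed points. This $\Lambda$ is infinite, so in subsection~\ref{ss:Y} we replace $W(\Lambda)$ by a locally finite complex $Y$ and prove hyperbolicity.

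\subsection{The cube complex $W$}\label{ss:W}

Let $S$ be the boundary of the $600$-cell, with vertex set $V$. It is a flag triangulation of the $3$-sphere with no induced $4$-cycle \cite{PS}. The word \emph{adjacent} always refers to $S$, and no vertex is adjacent to itself. Let $\Theta$ be the graph on $V$ whose edges join distinct non-adjacent vertices.

Let $I=\{0,1,2,3\}$, and fix a tetrahedron $A=\{a_0,a_1,a_2,a_3\}$ of $S$. For $s\in V$ put
$$\supp(s)=\{i\in I: s\text{ is not adjacent to }a_i\}.$$
Then $\supp(a_i)=\{i\}$. Every $\supp(s)$ is nonempty, because $A$ is a maximal simplex of a flag complex. Let $S_J$ be the full subcomplex on the vertices with $\supp(s)\subset J$. It is the link of the simplex $\{a_i:i\notin J\}$. So for $J\neq\emptyset$ it is a pair of points, a pentagon, an icosahedron, or $S$, and it contains $a_j$ for each $j\in J$. We need two facts.

\begin{itemize}
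\item[(S1)] $\Theta$ has no induced cycle of length at least $6$. Indeed, the endpoints of the first and fourth edges of such a cycle would span an induced $4$-cycle in $S$.
\item[(S2)] Deleting the vertices of a nonempty simplex from $S_J$ leaves a contractible complex. Indeed, what remains is a deformation retract of the complement of a closed face in the boundary of a convex polytope.
\end{itemize}

\begin{definition}
A \emph{state} is a triple $x=(\rho,M,o)$, where
\begin{itemize}
\item $\rho$ is a simplex of $S$, possibly empty;
\item $M\subset V\setminus\rho$ and $A\subset M\cup\rho$;
\item $o$ is an acyclic orientation of the induced subgraph $\Theta[M]$.
\end{itemize}
Vertices in $\rho$ are \emph{lifted}, and vertices outside $M\cup\rho$ are \emph{idle}. The \emph{position} of a vertex $s\notin\rho$ is ``idle'' if $s$ is idle, and otherwise it is the orientation of the edges of $\Theta[M]$ at $s$.

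If $\mu$ is disjoint from $\rho$ and $\rho\cup\mu$ is a simplex, then \emph{lifting} $\mu$ produces the state
$$x^\mu=(\rho\cup\mu,\ M\setminus\mu,\ o|_{M\setminus\mu}).$$
The cube complex $W$ has the states as its vertices. For each such pair $(x,\mu)$ it has a cube with vertex set $\{x^\nu:\nu\subset\mu\}$. The edge between $x$ and $x^s$ has \emph{type} $s$. We say that it \emph{lowers} $s$ when it is traversed from $x^s$ to $x$.
\end{definition}

Thus to lower $s$ is to choose a position for it. Either $s$ becomes idle, which is allowed when $s\notin A$, or $s$ is added to $M$ in a way that keeps the orientation acyclic. Adjacent vertices are not joined in $\Theta$, so the following holds.
\begin{itemize}
\item[(P)] If $s$ and $s'$ are adjacent, then lifting or lowering $s'$ changes neither the position of $s$ nor the set of $\Theta$-neighbors of $s$ in $M$.
\end{itemize}

Define $\supp(x)$ to be the union of the sets $\supp(s)$ for $s\in\rho\cup(M\setminus A)$. Then
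$$\supp(x^s)=\supp(x)\cup\supp(s).$$
Let $W_J$ consist of the cubes all of whose vertices have support in $J$. This stratifies $W$, and $W_\emptyset$ is the single state $w_0$ with $\rho=\emptyset$ and $M=A$. Each $W_J$ is connected: lower all lifted vertices, and then make the vertices of $M\setminus A$ idle one at a time.

Let $\Low(x)$ be the simplicial complex whose vertices are the ways to lower one element of $\rho$. Lowerings of distinct elements span a simplex if performing them together gives an acyclic orientation. It follows from the definition of the cubes that the link of $x$ in $W_J$ is the join
\begin{equation}\label{eq:link}
\Low(x)*\mathrm{Lk}(\rho,S_J).
\end{equation}

\begin{lemma}\label{lem:flag}
The complex $\Low(x)$ is flag.
\end{lemma}

\begin{proof}
Suppose that some lowerings are compatible in pairs but together create a directed cycle. A shortest directed cycle is an induced cycle of $\Theta$, since a chord would give a shorter one. By pairwise compatibility it passes through at least three of the lowered vertices. These lie in $\rho$, so no two of them are consecutive on the cycle. The cycle therefore has length at least $6$, contradicting (S1).
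\end{proof}

\subsection{The Morse functions}\label{ss:morse}

For a state $x$ and a vertex $s$, let $d_s(x)$ be the number of $\Theta$-neighbors of $s$ in $M$. Let $e$ be the edge that lowers $s$ from $x^s$ to $x$. Put $h(e)=0$ if $s$ is idle in $x$, and otherwise put
$$h(e)=(\text{out-degree of $s$ in $o$})-(\text{in-degree of $s$ in $o$}).$$
By (P), $h$ takes the same value on parallel edges. So there is a map $\varphi\colon W\to S^1$, affine on cubes, that sends vertices to $0$ and wraps each such edge $e$ around the circle $h(e)$ times.

Clearly $|h(e)|\leq d_s(x)$. If $s$ is idle, then $d_s(x)\geq1$. To see this, take $a_i$ not adjacent to $s$. It cannot be lifted in $x$, because $\rho\cup\{s\}$ is a simplex, so $a_i\in M$. Consequently
\begin{equation}\label{eq:extreme}
\begin{aligned}
h(e)=d_s(x)&\iff s\in M\text{ and $s$ is a source of }o,\\
h(e)=-d_s(x)&\iff s\in M\text{ and $s$ is a sink of }o.
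\end{aligned}
\end{equation}
An isolated vertex of $\Theta[M]$ counts as both a source and a sink.

\begin{proposition}\label{prop:fiber}
For $J\neq\emptyset$, the cover $\widehat W_J$ is homotopy equivalent to a finite complex. In particular, $\varphi$ is nonzero on $\pi_1(W_J)$.
\end{proposition}

\begin{proof}
\emph{Step 1. Two Morse functions.}
Let $f\colon\widehat W_J\to\R$ be the lift of $\varphi$. On vertices define
$$\delta(x)=\sum_{s\in\rho}\big(d_s(x)-\tfrac12\big),\qquad f_+=f+\delta,\qquad f_-=f-\delta .$$
By (P), along an edge $e$ that lowers $s$, the function $f_+$ changes by $h(e)-d_s(x)+\frac12$ and $f_-$ changes by $h(e)+d_s(x)-\frac12$. These changes are nonzero and agree on parallel edges. So $f_\pm$ extend to Morse functions that are affine on cubes. By \eqref{eq:extreme}, lowering $s$ increases $f_+$ exactly when $s$ becomes a source, and it decreases $f_-$ exactly when $s$ becomes a sink.

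\medskip\noindent
\emph{Step 2. The links.}
Consider the ascending link of $f_+$ at a vertex over the state $x=(\rho,M,o)$. It is a full subcomplex of \eqref{eq:link}.

Suppose $\rho\neq\emptyset$. Each $s\in\rho$ can be lowered as a source in exactly one way. These lowerings are jointly compatible, since a source lies on no directed cycle. So the ascending part of $\Low(x)$ is a nonempty simplex, and the ascending link is a cone.

Suppose $\rho=\emptyset$. The ascending link is then obtained from $S_J$ by deleting the sources of $o$ that lie in $S_J$. The vertices of $M$ outside $S_J$ are the $a_i$ with $i\notin J$, and they are isolated in $\Theta[M]$. So the deleted vertices are the sources of the restriction of $o$ to $M\cap S_J$. This set contains $a_j$ for $j\in J$, so it is nonempty. An acyclic orientation of a nonempty finite graph has a source, and no two sources are joined by an edge. Hence the deleted vertices span a nonempty simplex of $S_J$, and the ascending link is contractible by (S2).

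The same argument with sinks shows that all descending links of $f_-$ are contractible.

\medskip\noindent
\emph{Step 3. A finite core.}
Call a vertex \emph{low} if $f_+<-b$ and \emph{high} if $f_->b$. Since $\delta$ is bounded, we can choose $b$ so large that no cube contains both a low vertex and a high vertex. The cubes with no low or high vertex form a finite subcomplex.

We recover $\widehat W_J$ from this subcomplex by adding the low vertices in order of decreasing $f_+$, and the high vertices in order of increasing $f_-$. As in \cite{BB}, each addition cones off an ascending link of $f_+$ or a descending link of $f_-$. These links are contractible, so the inclusion of the finite subcomplex is a homotopy equivalence.

Finally, if $\varphi$ were zero on $\pi_1(W_J)$, then $\widehat W_J$ would have infinitely many components.
\end{proof}

\subsection{The complex $\Lambda$}\label{ss:Lambda}

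Fixed point free actions on contractible mapping telescopes go back to Conner--Floyd \cite{CF}, and their use for this problem is due to Leary \cite{Le}. We have only four colors, so we need a $3$-dimensional version.

\begin{lemma}\label{lem:Lambda}
Let $Q$ be cyclic of order $m\geq2$, where $m$ is not a prime power, and let $T\cong\Z$. Then $T\times Q$ acts simplicially on a contractible complex $\Lambda$ of dimension at most $3$, so that $T$ acts freely and cocompactly and $Q$ fixes no point.
\end{lemma}

\begin{proof}
We may let $Q$ act through a quotient. So assume that $Q=\langle g_1\rangle\times\langle g_2\rangle$, where $g_1$ and $g_2$ have distinct prime orders $p_1$ and $p_2$. Let $C_i$ be the unit circle in $\C$, with vertices at the $p_i$th roots of unity. Let $g_i$ rotate $C_i$ by one step, and let the other generator act trivially on it. Then $Q$ acts without fixed points on the $3$-sphere $C_1*C_2$.

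Let $P$ be the $2$-skeleton of the join cell structure. It is homotopy equivalent to a wedge of $2$-spheres. Write $e_i$ for an edge of $C_i$ with initial vertex $v_i$. There are two orbits of $2$-cells, represented by $v_1*e_2$ and $e_1*v_2$, and one orbit of $3$-cells, represented by $e_1*e_2$. All three orbits are free. The $\Z Q$-module $\pi_2(P)=H_2(P)$ is generated by
$$\zeta=\partial(e_1*e_2)=\pm(g_1-1)(v_1*e_2)\pm(g_2-1)(e_1*v_2).$$
It satisfies $N\zeta=0$, where $N\in\Z Q$ is the sum of the elements of $Q$.

Choose positive integers $k_1,k_2$ with $k_i\equiv1 \pmod{p_i}$, $p_2\mid k_1$ and $p_1\mid k_2$. The join of the maps $z\mapsto z^{k_i}$ is an equivariant cellular self-map of the sphere of degree $k_1k_2$. Its restriction to $P$ therefore sends $\zeta$ to $\beta\zeta$, for some $\beta\in\Z Q$ of augmentation $k_1k_2$. The element $\beta-\frac{k_1k_2}{p_1p_2}N$ lies in the augmentation ideal, so
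$$\beta\zeta=(g_1-1)\eta_1+(g_2-1)\eta_2\qquad\text{for some }\eta_1,\eta_2\in\pi_2(P).$$
Alter the restriction equivariantly on the two free orbits of $2$-cells, by $\eta_1$ and $\eta_2$ with suitable signs. This gives an equivariant map $\theta\colon P\to P$ with $\theta_*\zeta=0$. Hence $\theta$ is null-homotopic.

The bi-infinite mapping telescope of $\theta$ is contractible and $3$-dimensional. The group $T$ shifts it, and $Q$ fixes no point. To make it simplicial, triangulate $P$ equivariantly. On an iterated barycentric subdivision $P'$, choose equivariant simplicial approximations $P'\to P$ to the identity and to $\theta$. Then join consecutive copies of $P$ by the simplicial double mapping cylinder of $P\leftarrow P'\to P$.
\end{proof}

Replace $\Lambda$ by its barycentric subdivision, and color each vertex by the dimension of the corresponding simplex. Then $\Lambda$ is flag and colored by $I$, and $T\times Q$ preserves the colors.

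\subsection{The complex $Y$}\label{ss:Y}

Choose a $Q$-invariant, $T$-equivariant function $\ell$ from the vertices of $\Lambda$ to $\Z$. This is possible because $T$ acts freely on the set of $Q$-orbits of vertices. Choose an integer $r\geq1$ such that $|\ell(v)-\ell(v')|\leq r$ whenever $v$ and $v'$ span an edge. Put $U_\emptyset=\R$, and for a nonempty simplex $\sigma$ put
$$U_\sigma=\bigcap_{v\in\sigma}[\ell(v)-r,\ \ell(v)+r].$$
This is a nonempty interval of length at most $2r$. Define
$$Y=\{(w,\sigma,u)\in W(\Lambda)\times\R: u\in U_\sigma\}.$$
It is a subcomplex of the cube complex $W(\Lambda)\times\R$. Edges in the $\R$ direction are given a new type $t$, and the other edges keep their types from $W$. The group $T$ acts diagonally on $Y$, freely and cocompactly, and $Q$ acts through $\Lambda$.

The product $W(\Lambda)\times\R$ deformation retracts onto $Y$. Indeed, if $C$ is a cube of $W(\Lambda)$ whose interior points have simplex $\sigma$, then $C\times\R$ deformation retracts onto $(C\times U_\sigma)\cup(\partial C\times\R)$. Apply this to the cubes in order of decreasing dimension. In particular, $Y$ is connected.

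\begin{proposition}\label{prop:hyp}
The universal cover $\widetilde Y$ is a hyperbolic \textup{CAT}$(0)$ cube complex.
\end{proposition}

\begin{proof}
\emph{Step 1. The link condition.}
There are three kinds of edges at a vertex $(x,\sigma,u)$ of $Y$:
\begin{itemize}
\item lowerings, given by the vertices of $\Low(x)$, which replace $\sigma$ by the face with the appropriate colors;
\item lifts $(s,\tau)$, where $s$ can be lifted in $x$ and $\tau\supset\sigma$ is a simplex with $c(\tau)=c(\sigma)\cup\supp(s)$ and $u\in U_\tau$;
\item edges of type $t$, ending at a height $u\pm1\in U_\sigma$.
\end{itemize}
A set of such edges spans a cube, necessarily unique, exactly when the following conditions hold.
\begin{itemize}
\item Its lowerings span a simplex of $\Low(x)$.
\item For its lifts $(s,\tau)$, the vertices $s$ are pairwise adjacent and the simplices $\tau$ lie in a common simplex of $\Lambda$.
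\item It has at most one edge of type $t$, and that edge ends at a height in $U_\tau$ for each of its lifts $(s,\tau)$.
\end{itemize}
Since $\Low(x)$ and $\Lambda$ are flag, these conditions can be checked on pairs of edges. So the link is flag, and $\widetilde Y$ is CAT(0).

\medskip\noindent
\emph{Step 2. Geodesics whose types lie in a simplex.}
Let $\mu$ be a simplex of $S$, and let $\gamma$ be a geodesic edge path in $\widetilde Y$ with all types in $\mu\cup\{t\}$. We claim that $\gamma$ has at most four edges of each type $s\in\mu$.

Call a position of $s$ \emph{neutral} if it involves no edge of $\Theta$. This means that $s$ is idle, or that $s\in A$ and $s$ has no $\Theta$-neighbor in $M$. So at any vertex there is at most one way to lower $s$ to a neutral position.

The edges of type $s$ in $\gamma$ alternately lift and lower $s$. Let $e$ and $e'$ be two consecutive ones. The edges between them have type $t$ or a type adjacent to $s$, so (P) applies to them. We show that $e$ and $e'$ are dual to the same hyperplane in each of the following two cases.

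\smallskip
(a) \emph{The edge $e$ lowers $s$ to a position that is not neutral.} At each vertex $(x,\sigma,u)$ between $e$ and $e'$, the vertex $s$ can be lifted. This is because every lifted vertex either was already lifted at $e$ or lies in $\mu\setminus\{s\}$. Moreover $\supp(s)\subset\supp(x)$. For $s\notin A$ this holds because $s\in M$. For $s=a_i$ it holds because $a_i$ has a $\Theta$-neighbor in $M\setminus A$. So $(s,\sigma)$ is the only edge that lifts $s$ at this vertex. By Step~1 it spans a square with the next edge of $\gamma$, until $e'$ is reached. These squares form a ladder from $e$ to $e'$.

\smallskip
(b) \emph{The edge $e$ lifts $s$ from a neutral position, and $e'$ lowers $s$ to a neutral position.} By (P), the neutral lowering of $s$ is available at each vertex between $e$ and $e'$. It adds no edge to the oriented graph, so it is compatible with every lowering of another vertex. By Step~1 it also spans a square with every lift and with every edge of type $t$. Again we obtain a ladder from $e$ to $e'$.

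\smallskip
A geodesic crosses no hyperplane twice, so neither case occurs. If $\gamma$ had five edges of type $s$, then four consecutive ones would lower, lift, lower and lift $s$. By (a), both lowerings would be to neutral positions. The middle two edges would then be as in (b). This proves the claim.

\medskip\noindent
\emph{Step 3. Flat rectangles.}
A CAT(0) cube complex is hyperbolic if $\min(p,q)$ is bounded over all combinatorially isometrically embedded grids $[0,p]\times[0,q]$; see \cite[Theorem~3.1]{Ge}. Take such a grid with $p,q\geq1$. Let $T_1$ and $T_2$ be the sets of types of its horizontal and vertical edges.

Parallel edges have the same type, and each horizontal type meets each vertical type in some square. Hence $T_1$ and $T_2$ are disjoint, and every element of $T_1\setminus\{t\}$ is adjacent to every element of $T_2\setminus\{t\}$. Since $S$ has no induced $4$-cycle, one of these two sets spans a simplex. Say it is $T_1\setminus\{t\}$.

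By Step~2, the bottom side of the grid has at most $16$ edges of type other than $t$. Consider a run of $k\geq1$ consecutive edges of type $t$ on that side. Then $t\notin T_2$, so the row of squares along the run maps onto $e\times[u,u+k]\subset Y$ for some edge $e$ of $W(\Lambda)$. The interior points of $e$ have a nonempty simplex $\sigma$, because $W_\emptyset$ is a point. Hence $k\leq2r$. It follows that $p\leq16+34r$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:VF}]
Let $X=Y/T$, and let $\varphi\colon X\to S^1$ be induced by the projection to $W$. By Proposition~\ref{prop:hyp}, $X$ is compact and locally CAT(0), and $\pi_1(X)$ is hyperbolic. The map $\varphi$ is $Q$-invariant. It is nonzero on $\pi_1(X)$ by Proposition~\ref{prop:fiber}, since $Y$ contains a copy of $W_J$ for some $J\neq\emptyset$.

The group $Q$ preserves the $\R$ coordinate of $Y$ and fixes no vertex of $\Lambda$. So its fixed set in $X$ is the circle $(\{w_0\}\times\R)/T$, on which $\varphi$ is constant. We are therefore in the Model Situation. The group $G=\pi_1(X)\rtimes Q$ is hyperbolic, and $K=K_0\rtimes Q$ has infinitely many conjugacy classes of elements of order $m$.

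The deformation retraction onto $Y$ lifts to the cyclic covers, and $T$ acts freely on both of them. Hence
$$\widehat X\simeq(\widehat W(\Lambda)\times\R)/T .$$
By Proposition~\ref{prop:fiber} and Lemma~\ref{lem:glue}(2), this space is homotopy equivalent to a finite complex. Thus $K_0$ has type F, and $K$ has type VF.
\end{proof}

\begin{remark}
The group $K$ is not hyperbolic, so neither is $K_0$. This gives another proof of the theorem of Italiano, Martelli and Migliorini \cite{IMM} that a hyperbolic group can contain a non-hyperbolic subgroup of type F.
\end{remark}

\begin{remark}\label{rk:end}
The proof works for any finite group $Q$ that satisfies the conclusion of Lemma~\ref{lem:Lambda}, and gives a subgroup of type VF with infinitely many conjugacy classes of subgroups isomorphic to $Q$. This covers every finite group with a cyclic quotient whose order is divisible by two distinct primes. In particular, it covers all nontrivial nilpotent groups that are not of prime power order.

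Without the requirement of a hyperbolic ambient group, Leary \cite{Le} obtains every finite group not of prime power order. We do not know whether all of these occur inside hyperbolic groups. Our method needs $\dim\Lambda\leq3$, because spheres of higher dimension have no flag triangulation without induced $4$-cycles; see \cite{PS}.
\end{remark}

\begin{thebibliography}{99}

\bibitem{BB} M.~Bestvina and N.~Brady, \emph{Morse theory and finiteness properties of groups}, Invent. Math. 129 (1997), 445--470.

\bibitem{BCD1} N.~Brady, M.~Clay and P.~Dani, \emph{Morse theory and conjugacy classes of finite subgroups}, Geom. Dedicata 135 (2008), 15--22.

\bibitem{BCD2} N.~Brady, M.~Clay and P.~Dani, \emph{Morse theory and conjugacy classes of finite subgroups II}, arXiv:0905.0095.

\bibitem{BH} M.~R. Bridson and A.~Haefliger, \emph{Metric spaces of non-positive curvature}, Springer, 1999.

\bibitem{Bro1} K.~S. Brown, \emph{Cohomology of groups}, Springer, 1982.

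\bibitem{Bro2} K.~S. Brown, \emph{Finiteness properties of groups}, J. Pure Appl. Algebra 44 (1987), 45--75.

\bibitem{CF} P.~E. Conner and E.~E. Floyd, \emph{On the construction of periodic maps without fixed points}, Proc. Amer. Math. Soc. 10 (1959), 354--360.

\bibitem{Ey} P.~Eyssidieux, \emph{Orbifold K\"ahler groups related to arithmetic complex hyperbolic lattices}, arXiv:1805.00767.

\bibitem{FM} M.~Feighn and G.~Mess, \emph{Conjugacy classes of finite subgroups of Kleinian groups}, Amer. J. Math. 113 (1991), 179--188.

\bibitem{Ge} A.~Genevois, \emph{Hyperbolicities in CAT(0) cube complexes}, Enseign. Math. 65 (2019); arXiv:1709.08843.

\bibitem{Guo} L.~Guo, \emph{Infinitely many commensurability classes of hyperbolic $7$-manifolds that fiber over the circle}, arXiv:2611.30871.

\bibitem{IMM} G.~Italiano, B.~Martelli and M.~Migliorini, \emph{Hyperbolic $5$-manifolds that fiber over $S^1$}, Invent. Math. 231 (2023), 1--38.

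\bibitem{IMN} G.~Italiano, M.~Migliorini and A.~Ng, \emph{Improved algebraic fibrations of high-dimensional hyperbolic groups}, arXiv:2606.05091.

\bibitem{JNW} K.~Jankiewicz, S.~Norin and D.~T. Wise, \emph{Virtually fibering right-angled Coxeter groups}, J. Inst. Math. Jussieu 20 (2021), 957--987.

\bibitem{LMSSW} J.-F. Lafont, B.~Minemyer, G.~Sorcar, M.~Stover and J.~Wells, \emph{High-dimensional hyperbolic Coxeter groups that virtually fiber}, preprint, 2025.

\bibitem{Le} I.~J. Leary, \emph{On finite subgroups of groups of type VF}, Geom. Topol. 9 (2005), 1953--1976.

\bibitem{LN} I.~J. Leary and B.~E.~A. Nucinkis, \emph{Some groups of type VF}, Invent. Math. 151 (2003), 135--165.

\bibitem{LIP} C.~Llosa Isenrich and P.~Py, \emph{Subgroups of hyperbolic groups, finiteness properties and complex hyperbolic lattices}, Invent. Math. 235 (2024), 233--254; arXiv:2204.05788.

\bibitem{PS} P.~Przytycki and J.~\'Swi\c{a}tkowski, \emph{Flag-no-square triangulations and Gromov boundaries in dimension $3$}, Groups Geom. Dyn. 3 (2009), 453--468.

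\end{thebibliography}

\end{document}
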